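# Geodesic planes in geometrically infinite hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ratner and Shah proved that every geodesic plane in a finite-volume hyperbolic 3-manifold is closed or dense. We prove the same for every finitely generated Kleinian group whose limit set is the whole sphere. We also prove it inside the convex core of every acylindrical hyperbolic 3-manifold, with no assumption of geometric finiteness. The main new step shows that an end lying in the convex core contains no geodesic half-plane.

## 1. Introduction

Let M = Γ\ℍ³, where Γ < G = PSL₂(ℂ) is discrete, torsion-free and finitely generated. Write Λ for the limit set, Ω = S² ∖ Λ, and core(M) = Γ\hull(Λ). Let M\* be the interior of core(M). We assume M\* ≠ ∅, or equivalently that Γ is Zariski dense.

The problem is to decide when every geodesic plane in M\* is closed or dense.

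### Previous results

The dichotomy is known in the following cases, all geometrically finite:

- M has finite volume (Ratner [R], Shah [S]);
- M is convex cocompact and acylindrical (McMullen–Mohammadi–Oh [MMO1, MMO2]);
- M is geometrically finite and acylindrical (Benoist–Oh [BO]).

The higher-dimensional classification of Lee–Oh [LO] and the measure classification of Miller [Mi] assume convex cocompactness.

For geometrically infinite manifolds, the best result I know is in a preprint of Mj [Mj]. He assumes that Λ = S², that Γ has no parabolics, and that the compact core has incompressible boundary. Using Cannon–Thurston maps, he shows that a *minimal* closed PSL₂(ℝ)-invariant set is a single plane or everything.

### New results

By tameness, there is a compact submanifold N ⊂ M with M ∖ int N ≅ ∂N × [0,∞). We call the components of M ∖ int N the *ends* of M. They may contain cusps. An end E is *flaring* if E ∖ core(M) is unbounded. After enlarging N, we assume that every other end lies in core(M).

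Our only hypothesis concerns the flaring ends.

**(A)** If a component S of ∂N bounds a flaring end, then S is incompressible, and every π₁-injective cylinder (S¹×[0,1], ∂) → (N, ∂N) with a boundary circle on S can be deformed into ∂N.

Condition (A) is vacuous when Λ = S². It also holds whenever N is acylindrical.

Put H = PSL₂(ℝ). A frame Γg determines the circle g(ℝ∪∞), up to Γ. Let F_Λ ⊂ Γ\G be the closed set of frames whose circle meets Λ. Let F\* be the open set of frames whose circle *separates* Λ, meaning that both complementary open discs meet Λ.

**Theorem 1.** *Suppose M satisfies (A). Then F\* ⊂ F_Λ. If X ⊊ F_Λ is closed and H-invariant, then X ∩ F\* is a finite union of H-orbits. Each of these is closed in F\* and has non-elementary stabilizer.*

*Consequently, for a geodesic plane P meeting M\*, either P is dense in M or P ∩ M\* is closed in M\*. Only countably many planes are of the second kind, and any infinite family of them has dense union.*

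**Corollary 2.** *Let Γ be any finitely generated Kleinian group with limit set S². Then the orbit of every circle is closed or dense in the space of circles. If Γ has no non-elementary Fuchsian subgroup, every such orbit is dense.*

Torsion is allowed in Corollary 2, by Selberg's lemma.

**Corollary 3.** *If M has acylindrical compact core, then every geodesic plane in M\* is closed or dense, whatever the geometry of the ends.*

Examples outside all the results above include:

- degenerate limits of Schottky groups with Λ = S²;
- doubly degenerate punctured-surface groups, such as the commutator subgroup of the figure-eight knot group;
- acylindrical manifolds with both flaring and degenerate ends.

In Mj's setting, Theorem 1 describes all closed invariant sets, not only the minimal ones.

Some hypothesis on the flaring ends is necessary, since the dichotomy fails for certain quasifuchsian manifolds [MMO1]. One also cannot replace "closed in M\*" by "closed in M" [Z]. We make no claim about manifolds violating (A), such as singly degenerate surface groups.

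### Method

We use two ideas of Benoist and Oh. The first is to cut a noncompact convex core down to a compact set to which horocycles still return at every scale; this refines the thick recurrence of [MMO1, MMO2]. The second is to group the components of Ω according to the boundary components of the compact core, and to prove that these groups are uniformly separated.

In [BO] the cutting works because a horocycle spends little time deep in a cusp. For a degenerate end we prove the following substitute, which does not need (A).

**Theorem 4.** *Let E be an end of M contained in core(M). No geodesic half-plane has its image in {x ∈ E : d(x,N) ≥ 1}.*

The proof is a volume estimate. It uses neither Cannon–Thurston maps nor the ending lamination theorem.

## 2. Notation and quoted results

Points of upper half-space are written (ξ,r), with ξ ∈ ℂ and r > 0. Put j = (0,1). The projection π: Γ\G → M sends Γg to Γgj. Let A = {a_t} and U = {u_t}, where a_t(z) = eᵗz and u_t(z) = z+t for t ∈ ℝ.

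The preimage Ñ ⊂ ℍ³ of N is connected, and its accumulation set in S² is Λ.

Call a nonempty set W ⊂ Γ\G **thick** if it is compact and A-invariant, and there is k > 1 with the following property:

> for all y ∈ W and ρ > 0, there is t with ρ ≤ |t| ≤ kρ and yu_t ∈ W.

A thick set lies in F_Λ, since bounded geodesics have endpoints in Λ. None of its points has a periodic U-orbit, since A would shrink the period to zero inside a compact set.

A closed U-invariant set Y is *U-minimal with respect to W* if it meets W and yU is dense in Y for each y ∈ Y ∩ W. By Zorn's lemma, every closed U-invariant set meeting a compact set W contains such a Y.

Besides tameness [A, CG], we use three theorems.

**(Q1) Analytic tameness** (Canary [C1, C2]). There is v₀ < ∞ such that every compact subset of core(M) lies in the relative interior of a compact set K ⊂ core(M) whose frontier in core(M) has a unit neighbourhood of volume at most v₀.

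**(Q2) Covering theorem** (Thurston, Canary [C3]). Suppose a tame hyperbolic 3-manifold covers one of infinite volume. Then each geometrically infinite end of its non-cuspidal part has a neighbourhood on which the covering map is finite-to-one.

**(Q3) Polynomial divergence** ([BO, Proposition 6.2], building on [MMO1, MMO2]). This holds for any Zariski dense discrete Γ. Let W ⊂ F\* ∩ F_Λ be compact, let X ⊂ F_Λ be closed and H-invariant, and let Y ⊂ X be U-minimal with respect to W. Then X = F_Λ provided that:

1. for some k, each y ∈ Y ∩ W satisfies the displayed return property for all large ρ;
2. for some y ∈ Y ∩ W, the set X ∖ yH is not closed;
3. for some y ∈ Y ∩ W, the orbit yU is not periodic;
4. for some y ∈ Y ∩ W, there are tₙ → ∞ with ya_{−tₙ} ∈ W.

For thick W, conditions 1, 3 and 4 are automatic. Hence:

**(2.1)** *If W ⊂ F\* is thick and X ≠ F_Λ, then yH is open in X for every y ∈ Y ∩ W.*

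## 3. Proof of Theorem 4

Let Ê ⊂ hull(Λ) be the full preimage of E ∖ N. Suppose a closed half-plane Π₀ lies in Ê, at distance at least 1 from Ñ. Let P be the plane containing it, and let C be the boundary circle of P.

We will show that translates of Π₀ cannot be packed tightly enough to pass through the frontiers given by (Q1).

### Step 1. Ê contains no plane and no wedge

A *wedge* is a union of two half-planes that lie in different planes and have the same boundary geodesic. (For planes, compare [Mj, §3].)

A plane or wedge divides ℍ³ into two regions, each containing a half-space. If it lies in Ê, then the connected set Ñ lies in one region. The closure of the other region is connected, misses Ñ and meets Ê, so it lies in Ê. Thus hull(Λ) contains a half-space disjoint from Ñ. The ideal disc of this half-space lies in Λ. This is impossible, because Ñ accumulates at every point of Λ.

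### Step 2. A proper half-plane and a cone

Choose a closed arc I in the interior of the ideal arc of Π₀. Let Π ⊂ Π₀ be the half-plane it spans, and fix o in the interior of Π.

The map Π → M is proper. Otherwise there are pₙ → ∞ in Π and γₙ ∈ Γ with γₙpₙ bounded. Since d(pₙ, ∂Π₀) → ∞, a subsequence of γₙΠ₀ converges to a whole plane. This plane stays at distance at least 1 from Ñ, so it lies in Ê, contradicting Step 1.

It follows that for each R ≥ 0 the set

  Γ(R) = {γ ∈ Γ : d(γo, Π) ≤ R}

is finite.

Choose a nondegenerate closed arc J in the interior of I. We may arrange that

  γJ ∩ J = ∅ whenever γ ≠ 1 and γC = C.  (3.1)

Indeed, suppose infinitely many γₙ preserve C and satisfy γₙJ ∩ J ≠ ∅. Pass to a subsequence with γₙo → α, γₙ⁻¹o → β, and γₙ → α locally uniformly off β. Then α ∈ J or β ∈ J. The points γₙo and γₙ⁻¹o lie in P, so infinitely many of them lie in Π. This contradicts the finiteness of Γ(0). So only finitely many elements violate (3.1), and we shrink J around a point fixed by none of them.

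Let Σ ⊂ Π be the union of the rays from o to J. Seen from o, the sets Σ and P ∖ Π are separated by a positive angle. Hence there is c₀ such that:

**(3.2)** *Every segment from Σ to the closure of P ∖ Π passes within c₀ of o.*

The objects Π, o, J and c₀ are now fixed. Let R > 2c₀+2, and put b = R/2 − c₀ − 1. At the end we let R → ∞.

### Step 3. Translates through a common ball separate

**Lemma 3.1.** *Let x ∈ ℍ³ and γ₁, γ₂ ∈ Γ, with d(x, γᵢΣ) ≤ 1 for i = 1,2. Write oᵢ, Πᵢ, Pᵢ, Cᵢ for the γᵢ-translates of o, Π, P, C. Suppose d(o₁,Π₂) > R and d(o₂,Π₁) > R. Then:*

*(i) P₁ ∩ P₂ = ∅;*

*(ii) if d(x,o₁) ≤ d(x,o₂), then d(o₁,P₂) ≥ b.*

*Proof.* Choose pᵢ ∈ γᵢΣ within distance 1 of x.

(i) Let ξ ∈ C₁ ∩ C₂. The unit-speed rays from p₁ and p₂ to ξ stay within distance 2 of each other. Suppose one of them reaches the boundary of its half-plane Πᵢ. By symmetry, assume the first ray does so no later than the second. By (3.2), the first ray passes within c₀ of o₁ while the second is still in Π₂. This gives d(o₁,Π₂) ≤ c₀+2 < R, a contradiction.

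Therefore C₁ ∩ C₂ ⊂ γ₁I ∩ γ₂I. In particular P₁ ≠ P₂. If the planes met, their common geodesic would have both endpoints in each arc γᵢI. It would then bound a half-plane inside each Πᵢ. These two half-planes form a wedge in Ê, contradicting Step 1.

(ii) Let q ∈ P₂ be the point nearest to o₁, and put d = d(o₁,q). If q ∈ Π₂, then d > R. Otherwise (3.2) gives

  d(p₂,o₂) + d(o₂,q) − 2c₀ ≤ d(p₂,q) ≤ 1 + d(x,o₁) + d ≤ 2 + d(p₂,o₂) + d.

So d(o₂,q) ≤ d+2c₀+2. Hence R < d(o₁,o₂) ≤ 2d+2c₀+2. ∎

### Step 4. A packing estimate

**Lemma 3.2.** *Let P₁,…,Pₘ be pairwise disjoint planes, each within distance 1 of x. Let oᵢ ∈ Pᵢ, and suppose dᵢ := d(x,oᵢ) ≥ b. Suppose also that d(oᵢ,Pₗ) ≥ b whenever i ≠ l and dᵢ ≤ dₗ. Then*

  ∑ᵢ exp(−dᵢ) ≤ c₁ / sinh b,

*where c₁ is an absolute constant.*

*Proof.* Use the hyperboloid model in ℝ × ℝ³, with ⟨(t,v),(t′,v′)⟩ = −tt′ + v·v′ and x = (1,0). Let nᵢ = (tᵢ,vᵢ) be a unit normal to Pᵢ. Then sinh d(p,Pᵢ) = |⟨p,nᵢ⟩| for p ∈ ℍ³.

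In particular |tᵢ| ≤ sinh 1, so the nᵢ lie in a fixed compact set. Partition this set into an absolute number of pieces on each of which ⟨n,n′⟩ > 0. It suffices to treat one piece.

Disjointness of the planes then gives ⟨nᵢ,nₗ⟩ ≥ 1. Thus ⟨nᵢ−nₗ, nᵢ−nₗ⟩ ≤ 0, that is, |vᵢ−vₗ| ≤ |tᵢ−tₗ|. If i ≠ l and dᵢ ≤ dₗ, it follows that

  sinh b ≤ |⟨oᵢ, nₗ−nᵢ⟩| ≤ (cosh dᵢ + sinh dᵢ) |tᵢ−tₗ|.

So for all i ≠ l,

  |tᵢ−tₗ| ≥ sinh b · max{exp(−dᵢ), exp(−dₗ)}.

Order the planes by tᵢ and sum over consecutive pairs. All terms exp(−dᵢ) but the last add up to at most 2 sinh 1 / sinh b. The last is at most exp(−b) ≤ 1/sinh b. ∎

### Step 5. The volume contradiction

Let ν be angular measure on C, seen from o. If γC ≠ C, then C ∩ γC has at most two points. Remove from J small open neighbourhoods of these points, for all such γ in the finite set Γ(R). Together with (3.1), this gives a compact set J′ ⊂ J with

  ν(J′) ≥ ν(J)/2, and J′ ∩ γJ′ = ∅ for all γ ∈ Γ(R) ∖ {1}.

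Let Σ′ consist of the points at distance at least τ from o on the rays from o to J′. Take τ ≥ b+3 so large that

  d(Σ′, γΣ′) > 2 for all γ ∈ Γ(R) ∖ {1}.  (3.3)

This is possible because J′ and γJ′ are disjoint compact sets.

Define φ(x) = exp(−d(x,o)) if d(x,Σ′) ≤ 1, and φ(x) = 0 otherwise. Define a function on M by

  Φ(x) = ∑_{γ∈Γ} φ(γ⁻¹x).

Suppose distinct γ₁, γ₂ both contribute to this sum. By (3.3), neither γ₂⁻¹γ₁ nor γ₁⁻¹γ₂ lies in Γ(R), so Lemma 3.1 applies. Applying Lemma 3.2 to finite partial sums gives

  Φ ≤ c₁ / sinh b everywhere.  (3.4)

By (Q1), choose K whose relative interior contains the image of Σ ∩ B̄(o,τ). Let L be its frontier in core(M), and let L̃ ⊂ ℍ³ be the preimage of L. Each ray from o to J′ maps properly into core(M), so it meets L̃ ∩ Σ′.

Take a maximal 2-separated subset {zₙ} of L̃ ∩ Σ′. Each of these rays meets some ball B(zₙ,2). The rays in P from o that meet this ball have ν-measure O(exp(−d(o,zₙ))). The open balls B(zₙ,1) are disjoint and lie in the unit neighbourhood 𝒩₁(L̃). On B(zₙ,1) we have φ ≥ exp(−1−d(o,zₙ)).

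Hence, for an absolute constant c₂,

  ν(J)/2 ≤ c₂ ∫_{𝒩₁(L̃)} φ = c₂ ∫_{𝒩₁(L)} Φ ≤ c₁c₂v₀ / sinh b.

The left side is positive and independent of R. The right side tends to zero as R → ∞. This contradiction proves Theorem 4. ∎

## 4. The flaring ends

From now on assume (A). If Λ = S², this section is vacuous.

By a *lifted end* we mean a component of the preimage of an end. The lifted ends form a locally finite family of disjoint closed sets, with boundaries in Ñ. Let {Eᵢ} be those lying over flaring ends, and let Γᵢ be the stabilizer of Eᵢ.

By incompressibility, Γᵢ ≅ π₁(S) for a component S of ∂N. The genus of S is at least two, since rank-two cusps do not flare. Moreover:

**(4.1)** *No nontrivial element of Γᵢ preserves another lifted end.*

Indeed, such an element gives a π₁-injective cylinder in N whose lift joins different components of ∂Ñ. This cylinder cannot be deformed into ∂N.

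The next proposition plays the role of the trees of discs in [BO, §11].

**Proposition 4.1.** *There are constants R₀, κ > 0 and a Γ-equivariant family of compact sets Dᵢ ⊂ S² with the following properties.*

*(a) Each component of Ω lies in some Dᵢ.*

*(b) No Dᵢ contains a circle separating Λ.*

*(c) The Hausdorff distance between Eᵢ and hull(Dᵢ) is at most R₀.*

*(d) In any upper half-space coordinates, if i ≠ l and both Dᵢ and Dₗ have Euclidean diameter at least δ, then their Euclidean distance is at least κδ. In particular, the Dᵢ are disjoint.*

*Proof.* The cover Γᵢ\ℍ³ is homeomorphic to S × ℝ. The lift of S divides it into two product regions, Γᵢ\Eᵢ and

  E′ = Γᵢ\(ℍ³ ∖ int Eᵢ).

We first show that E′ is a convex cocompact end.

A parabolic element of Γᵢ preserves a small horoball disjoint from Ñ. So it preserves the lifted end containing that horoball, which must be Eᵢ by (4.1). Thus E′ meets no sufficiently small cusp neighbourhood.

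Suppose E′ is geometrically infinite. Then some smaller product neighbourhood of this end maps into M ∖ N. Otherwise a sequence exiting the end maps into N. After moving its points a bounded distance, they all map to one point, contradicting (Q2).

The preimage in ℍ³ of this smaller neighbourhood is connected, Γᵢ-invariant, and disjoint from Ñ ∪ Eᵢ. So Γᵢ preserves another lifted end, contradicting (4.1).

Hence E′ is compactified by a closed surface Γᵢ\Vᵢ, where Vᵢ is an invariant component of the domain of discontinuity of Γᵢ. The set (ℍ³ ∖ int Eᵢ) ∪ Vᵢ is a neighbourhood of Vᵢ in the closed ball, and Γᵢ acts on it cocompactly. Put

  Dᵢ = S² ∖ Vᵢ.

Then Eᵢ accumulates only on Dᵢ, and ℍ³ ∖ int Eᵢ accumulates only on the closure of Vᵢ. In particular Λ lies in the closure of Vᵢ.

(a) Each point of Ω has a half-space neighbourhood missing Ñ ∪ hull(Λ). This half-space lies in some Eᵢ, so the point lies in Dᵢ. The index i is locally constant on Ω.

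(b) If a circle lies in Dᵢ, then the connected set Vᵢ lies on one side of it. The open disc on the other side misses Λ.

(c) The set hull(Dᵢ) ∖ int Eᵢ is closed in (ℍ³ ∖ int Eᵢ) ∪ Vᵢ. So it is compact modulo Γᵢ, and lies within bounded distance of Eᵢ.

Conversely, ∂Eᵢ is compact modulo Γᵢ, so it lies within some distance R of hull(Dᵢ). Suppose a point of Eᵢ is farther away than R. The ray from this point heading directly away from hull(Dᵢ) never meets ∂Eᵢ. So it stays in Eᵢ and ends in Dᵢ. This is impossible, since its distance from hull(Dᵢ) tends to infinity.

There are finitely many Γ-orbits of the Eᵢ, so a single R₀ works for all i.

(d) Let Qᵢₗ be the set of points within R₀+2 of both Eᵢ and Eₗ. It lies in the (R₀+2)-neighbourhood of Ñ, which equals ΓB for some compact set B.

If γQᵢₗ meets B, then (γEᵢ, γEₗ) belongs to a fixed finite set of pairs. By (4.1), this pair determines γ. So each Qᵢₗ is bounded, and the nonempty ones fall into finitely many Γ-orbits. Their diameters are therefore bounded by a constant ℓ.

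The distance d from (ξ,h) to the geodesic with endpoints ξ and ζ satisfies sinh d = h/|ξ−ζ|. Combined with (c), this gives

  d((ξ,h), Eᵢ) ≤ R₀+1 whenever ξ ∈ Dᵢ and 0 < h ≤ diam(Dᵢ)/2.  (4.2)

Now let ξ ∈ Dᵢ and ξ′ ∈ Dₗ satisfy |ξ−ξ′| < δ/2. By (4.2), every point (ξ,h) with |ξ−ξ′| < h ≤ δ/2 lies in Qᵢₗ. Hence |ξ−ξ′| ≥ δ·exp(−ℓ)/2. Take κ = exp(−ℓ)/2. ∎

## 5. A thick set meeting every separating orbit

**Proposition 5.1.** *There is a thick set W ⊂ F\* that meets every H-orbit in F\*.*

Put

  T = max(2, 2/κ),  R₁ = R₀ + 2 + log(T+1).

If there are no flaring ends, take T = 2 and R₀ = 0. All constants below depend only on M and N.

Let Z be the set of frames Γg satisfying both of these conditions:

- d(gj, Ñ) ≤ R₁;
- for each i, the closed disc of radius R₁ about gj in the plane of g contains a point at distance at least 1 from hull(Dᵢ).

Both conditions are closed, so Z is compact. A non-separating circle bounds a disc in Ω, so by Proposition 4.1(a) its plane lies in some hull(Dᵢ). Hence Z ⊂ F\*.

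Fix x = Γg ∈ F\*. By Proposition 4.1(b), its circle lies in no single Dᵢ. By Sierpiński's theorem, a circle is not a countable disjoint union of two or more nonempty closed sets. So the circle has a point outside all the Dᵢ.

Moving x along its H-orbit, we may assume that this point is g(∞). Conjugating Γ, we may assume g = 1. The plane of x is now P = {(ξ,r) : ξ ∈ ℝ}, and every Dᵢ is bounded in ℂ.

Let Δ(ξ,r) ⊂ ℂ denote the open disc of centre ξ and radius r. Call z = (ξ,r) ∈ P

- **clear** if Δ(ξ,r) meets no Dᵢ of diameter greater than Tr;
- **good** if it is clear and d(z,Ñ) ≤ R₁.

**Lemma 5.2.** *A clear point within R₀+2 of some Eᵢ is good. If m ∈ H and mj is good, then xm ∈ Z.*

*Proof.* Let z = (ξ,r) be clear, and fix i. Either Dᵢ misses Δ(ξ,r), or Dᵢ ⊂ Δ(ξ,(T+1)r). Move vertically from z, down in the first case and up in the second. Within distance R₁ we reach a point z′ with d(z′, hull Dᵢ) ≥ R₀+1. This proves the second assertion.

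It also shows that z′ ∉ Eᵢ. If z ∈ Eᵢ, the segment from z to z′ meets ∂Eᵢ ⊂ Ñ. If z ∉ Eᵢ, the shortest segment from z to Eᵢ ends on ∂Eᵢ. The first assertion follows. ∎

**Lemma 5.3.** *Suppose ξ ∈ ℝ, and Dᵢ meets Δ(ξ,s) and has diameter greater than Ts. Then there are good points (ξ⁻,s) and (ξ⁺,s) with ξ⁻ < ξ < ξ⁺ and |ξ^± − ξ| ≤ diam Dᵢ + 2s.*

*Proof.* By the intermediate value theorem, choose ξ^± in the stated ranges at Euclidean distance exactly s from Dᵢ. By Proposition 4.1(d), any other Dₗ of diameter greater than Ts is at distance at least κTs ≥ 2s from Dᵢ. So both points (ξ^±,s) are clear. By (4.2) they lie within R₀+2 of Eᵢ. Apply Lemma 5.2. ∎

Consider the open Γ-invariant set

  𝒪 = {z ∈ ℍ³ : d(z,Ñ) < 1} ∪ ⋃ᵢ Eᵢ.

By Lemma 5.2, clear points of P ∩ 𝒪 are good. By Theorem 4, **every geodesic half-plane meets 𝒪**. Together with Lemma 5.3, this shows that P contains a good point.

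**Lemma 5.4.** *For each R there is c > 0, independent of x, with the following property. If (ξ,r) ∈ P is within R of Ñ, then there is (ξ′,s) ∈ P ∩ 𝒪 with |ξ′−ξ| < r and cr ≤ s < r.*

*Proof.* The points (t,σ) with t ∈ ℝ, σ > 0 and t²+σ² < 1 form a half-plane. So the open sets

  {y ∈ Γ\G : π(y u_t a_{log σ}) ∈ Γ\𝒪},

indexed by these points, cover Γ\G. Finitely many of them cover the compact set of frames based within R of N. Let c be the least σ used, and apply this to the frame y = x u_ξ a_{log r}. ∎

Put η = 1/(16T).

**Lemma 5.5.** *There is λ > 0 such that each good point (ξ,r) has two good "children" (ξ₊,r₊) and (ξ₋,r₋) satisfying*

  r/4 ≤ ±(ξ_± − ξ) ≤ (T+1)r,  λr ≤ r_± ≤ ηr.

*Proof.* The point (ξ+r/2, ηr) lies within R₁+1+log(1/η) of Ñ. Lemma 5.4 gives (ξ′,s) ∈ P ∩ 𝒪 with

  |ξ′ − ξ − r/2| < ηr,  cηr ≤ s < ηr.

If this point is clear, it is good, and we take it as the right child.

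Otherwise some Dᵢ of diameter greater than Ts meets Δ(ξ′,s) ⊂ Δ(ξ,r). Since (ξ,r) is clear, diam Dᵢ ≤ Tr. Take the right-hand point given by Lemma 5.3. Its abscissa lies between ξ′ and ξ′+Tr+2s, so it satisfies the required bounds.

The left child is constructed symmetrically. Put λ = cη. ∎

*Proof of Proposition 5.1.* To a good point (ξ,r), attach the interval [ξ−2Tr, ξ+2Tr]. The intervals of its children have radius at most r/8. They lie inside the parent interval and are at least r/4 apart. Starting from one good point and iterating, we obtain a Cantor set Θ ⊂ ℝ.

Let ζ ∈ Θ and 0 < h ≤ diam Θ. In the nested sequence of intervals containing ζ, take the first of length at most h. Its good point (ξ,r) satisfies λh ≤ 4Tr ≤ h. Put ε = λ/(16T). Then:

**(5.1)** *(ζ,h) lies within 1+log(4T/λ) of a good point.*

**(5.2)** *There is ζ′ ∈ Θ with εh ≤ |ζ−ζ′| ≤ h.*

For (5.2), choose ζ′ in the child interval not containing ζ.

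Define the nonempty A-invariant set

  W_x = {xm : m ∈ H, m(0) ∈ Θ, m(∞) ∈ Θ}.

Let w be a point of height h on a geodesic with both endpoints in Θ. Then h ≤ diam Θ, and one endpoint ζ is within horizontal distance h of w. So d(w,(ζ,h)) ≤ 1. By (5.1) and Lemma 5.2, W_x ⊂ ZB for a compact set B ⊂ H independent of x.

To check the return property, let xm ∈ W_x and ρ > 0. Let w be the image under m of the point (0,ρ) ∈ P, and take h and ζ as above. Apply (5.2) at the scales h and εh/2. This gives three points of Θ, all within h of ζ, that are pairwise at least ε²h/2 apart.

Seen from w, these points are separated by angles at least some θ = θ(ε) > 0. So one of them makes an angle at least θ/2 with both m(0) and m(∞). Write this point as m(t). Then

  ρ/k₀ ≤ |t| ≤ k₀ρ, where k₀ = cot(θ/4),

and xmu_t ∈ W_x. Thus W_x has the return property with k = k₀².

Let W be the closure of the union of the sets W_x, one for each H-orbit in F\*. It is A-invariant and lies in the compact set ZB ⊂ F\*. The return property passes to limits, because {t : ρ ≤ |t| ≤ kρ} is compact. So W is thick. ∎

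## 6. Proof of Theorem 1

Let W be given by Proposition 5.1. Then F\* = WH ⊂ F_Λ. Let X ⊊ F_Λ be closed and H-invariant, and let x ∈ X ∩ F\*.

**The stabilizer H_x is non-elementary.** We argue as in [BO, §8]. The closure X′ of xH meets W. Choose Y ⊂ X′ that is U-minimal with respect to W, and choose y ∈ Y ∩ W.

By (2.1), yH is open in X′, so it equals xH. This orbit is therefore locally closed, and the orbit map H_y\H → yH is a homeomorphism.

Consider the set of limits of sequences yu_{tₙ} with |tₙ| → ∞. It is a closed U-invariant subset of Y, and it meets W by thickness. By minimality it contains y. So there are |tₙ| → ∞ and δₙ ∈ H_y with δₙu_{tₙ} → 1.

Let e₁ ∈ (ℝ²∖{0})/± be the class of the first basis vector, whose stabilizer in H is U. Then δₙe₁ → e₁. For large n we have δₙe₁ ≠ e₁, since otherwise yU would be periodic. So the orbit H_y e₁ is not discrete.

An elementary torsion-free Fuchsian group is trivial or cyclic, and all its orbits in (ℝ²∖{0})/± are discrete. Hence H_y is non-elementary, and so is its conjugate H_x.

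**The orbit xH is open in X.** Choose a non-elementary convex cocompact subgroup of H_x, and let Λ′ ⊂ ℝ∪∞ be its limit set. The set

  W′ = {xm : m ∈ H, m(0) ∈ Λ′, m(∞) ∈ Λ′}

is compact and A-invariant. It is thick, because Λ′ is uniformly perfect. Since W′ ⊂ xH ⊂ F\*, applying (2.1) to X and W′ shows that xH is open in X.

**Finiteness and closedness.** The orbits in X ∩ F\* are disjoint and open in X. They cover the compact set X ∩ W, and each of them meets it. So there are only finitely many. Each is the complement in X ∩ F\* of the others, and hence is closed in F\*.

**Planes.** Every frame based in M\* lies in F\*, and π is proper. So if xH is closed in F\*, then π(xH) ∩ M\* is closed in M\*. Otherwise xH is dense in F_Λ, and π(xH) is dense in π(F_Λ) = M. Likewise, the finiteness statement shows that any infinite family of planes meeting M\* has dense union.

Finally, a circle with non-elementary stabilizer passes through three fixed points of nontrivial elements of Γ. There are only countably many such circles. This proves Theorem 1. ∎

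When Λ = S², condition (A) is vacuous and F\* = Γ\G. Corollary 2 then follows from the correspondence between H-orbits in Γ\G and Γ-orbits in the space G/H of oriented circles. Corollary 3 follows because an acylindrical core satisfies (A).
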